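\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\newcommand{\SM}{\textsc{StackMST}}
\newcommand{\NC}{\textsc{NestedComponents}}
\newcommand{\LC}{\textsc{LabelCover}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\E}{\mathop{\mathbb{E}}\nolimits}
\newcommand{\eps}{\varepsilon}

\title{The Stackelberg Minimum Spanning Tree Game\\ with Bounded Costs Has Approximation Threshold Four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the Stackelberg Minimum Spanning Tree game (\SM), a leader prices the blue edges of an $n$-vertex graph whose red edges have fixed costs, and is paid for the blue edges of a minimum spanning tree. If the red costs are within a factor $W$ of each other, a single price gives a $(1+\ln W)$-approximation.

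We determine the approximability of the game with bounded costs. For every fixed $W$ and $\eps>0$ we give a polynomial-time $(4+\eps)$-approximation, and we prove that ratio $4-\eps$ is NP-hard when $W$ is a large enough constant. The same number marks a jump in the complexity of the game with arbitrary costs. Ratio $4+\eps$ is attainable in time $2^{\tilde O(\sqrt n)}$, whereas ratio $4-\eps$ needs time $2^{n^{1-o(1)}}$ under the Satisfiability Hypothesis.

More generally, if the costs lie in $m$ intervals of bounded ratio, the threshold is between $m+1$ and $m+\ln m+3$. In particular, \SM{} has no constant-factor approximation unless $\mathrm P=\mathrm{NP}$. Under the Satisfiability Hypothesis, the best ratio attainable in time $2^{O(n^\delta)}$ is $(1+o(1))/\delta$ as $\delta\to0$.
\end{abstract}

\section{Introduction}

Imagine a carrier preparing an offer for a client who must connect a number of offices. The carrier knows what its rivals charge for each of their links. It also knows that the client will put all offers together and order a cheapest spanning tree. One option is a flat rate for all of the carrier's links. This loses more and more revenue as the rivals' prices spread out. How much of that revenue can an efficient algorithm recover?

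The situation is modeled by the \emph{Stackelberg Minimum Spanning Tree} game, or \SM, of Cardinal, Demaine, Fiorini, Joret, Langerman, Newman and Weimann~\cite{C11}. An instance is a graph $G=(V,R\cup B)$ on $n$ vertices. The \emph{red} edges $R$ connect $V$ and have fixed nonnegative costs. The \emph{leader} assigns a price $p(e)$ to each \emph{blue} edge $e\in B$. The \emph{follower} then buys a minimum spanning tree, breaking ties in favor of blue edges. The leader's revenue is the total price of the blue edges bought, and $\OPT$ denotes the largest possible revenue. We write $k$ for the number of distinct red costs and $W$ for a bound on the ratio between any two positive ones.

\paragraph{Related work.}
Cardinal et al.~\cite{C11} proved that \SM{} is APX-hard and that the best single price is a $\min\{k,1+\ln|B|,1+\ln W\}$-approximation. They showed that a natural linear program has an integrality gap of the same order, and asked whether a constant ratio is possible. The game is NP-hard on planar graphs and polynomial on graphs of bounded treewidth~\cite{C13}. Bil\`o, Gual\`a, Leucci and Proietti~\cite{BGLP} obtained ratio $7/4+\eps$ when the leader may offer every edge missing from a red tree. We know of no published improvement of either bound of~\cite{C11} for general graphs. Briest, Hoefer and Krysta~\cite{BHK} extended the single-price analysis to other followers. For a follower who buys a shortest path, ratio $2-\eps$ is NP-hard~\cite{BCKLN}. See~\cite{GHRW} for recent work on the complexity of such games.

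The constant $4$ is familiar from graph vertex pricing. Balcan and Blum~\cite{BB} gave a $4$-approximation for that problem. Lee~\cite{Lee}, building on~\cite{KKMS}, proved a matching lower bound by a reduction from Unique Games. We borrow from Lee the use of acyclic digraphs without large directed cuts~\cite{ABGLS}. Our second reduction uses Feige's partition systems~\cite{Feige}. Our rounding combines three known ideas: shared random thresholds~\cite{KT}, dividing by the probability that a resource is still available~\cite{Alaei}, and top-down conditioning in a tree of variables~\cite{GKR}.

Lower bounds on running time assume the \emph{Satisfiability Hypothesis} (SH) of Stearns and Hunt~\cite{SH}; see also~\cite{MIT}. We use it in the following form: for no $\delta<1$ can 3SAT be decided in time $2^{O(N^\delta)}$ on formulas of size $N$.

\paragraph{Our results.}
A \emph{band} of ratio $W$ is an interval contained in $[c,Wc]$ for some $c>0$. Define
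\[
\rho_1=4,\qquad \rho_m=\frac{\rho_{m-1}^2}{\rho_{m-1}-1}=\rho_{m-1}+1+\frac1{\rho_{m-1}-1}.
\]
By induction, $m+3\le\rho_m\le m+\ln m+3$. We prove the following.
\begin{enumerate}
\item With bounded costs, the approximation threshold is exactly $4$. For all fixed $W$ and $\eps>0$ there is a deterministic polynomial-time $(4+\eps)$-approximation (Section~\ref{sec:alg}). It rounds a new linear program (Section~\ref{sec:lp}). For every $\eps>0$ there is a constant $W$ for which ratio $4-\eps$ is NP-hard (Section~\ref{sec:four}).
\item If the costs lie in $m$ bands of bounded ratio, arbitrarily far apart, then ratio $\rho_m+\eps$ is attainable in polynomial time and ratio $m+1-\eps$ is NP-hard (Sections~\ref{sec:alg} and~\ref{sec:bands}). So the constant ratio asked for in~\cite{C11} exists for bounded costs, but not in general unless $\mathrm P=\mathrm{NP}$.
\item With arbitrary costs, ratio $\rho_m+\eps$ is attainable in time $2^{\tilde O(n^{1/(m+1)})}$. Under SH, the infimum of the ratios attainable in time $2^{O(n^\delta)}$ equals $4$ for every $\delta\in(1/2,1)$, and lies between $1/\delta$ and $1/\delta+\ln(1/\delta)+3$ for every $\delta\in(0,1)$ (Section~\ref{sec:alg}).
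\end{enumerate}

\section{Basic Results}\label{sec:basic}

We contract red edges of cost $0$. For the algorithms we may also assume that the red edges form a tree and that there are no loops or parallel blue edges. Running times omit a factor polynomial in the input length. We write $[q]=\{1,\dots,q\}$.

A \emph{sale} is a set $F\subseteq B$, with prices chosen among the red costs, such that the follower buys all of $F$ when the other blue edges are withheld. By \cite[Lemma~1]{C11}, $\OPT$ is the largest revenue $p(F)$ of a sale.

A \emph{$c$-cluster} is a component of the graph on $V$ formed by the red edges of cost less than $c$. An edge \emph{leaves} a vertex set if exactly one of its ends is in the set. A \emph{certificate} for a priced blue edge $e$ is a union $S_e$ of $p(e)$-clusters that $e$ leaves. A \emph{certified list} is a list of blue edges, each with a certificate and a price among the red costs, such that whenever an entry $f$ leaves the certificate of another entry $e$, the entry $f$ comes before $e$ and $p(f)\ge p(e)$.

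\begin{lemma}\label{lem:cert}
The edges of a certified list are distinct and form a sale. Conversely, every sale $F$ can be arranged as a certified list with nonincreasing prices in which
\begin{enumerate}
\item[(a)] $S_e$ is a component of the graph formed by the edges of $R\cup F$ cheaper than $e$;
\item[(b)] edges of equal price have disjoint certificates;
\item[(c)] if $p(f)<p(e)$ and $S_f$ meets $S_e$, then $S_e$ contains $S_f$ and both ends of $f$.
\end{enumerate}
\end{lemma}
\begin{proof}
Two occurrences of one edge would each have to precede the other. Run Kruskal's algorithm, scanning blue edges of equal price in reverse list order. When $e$ is reached, no edge scanned so far leaves $S_e$. So $e$ is bought.

Conversely, the edges of $F$ of price $c$ form a forest on the components of the graph of cheaper edges. Root its trees, let $S_e$ be the child end of $e$, and list deeper edges first. This gives a certified list satisfying (a) and (b), and (c) follows from (a).
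\end{proof}

It follows that a subset of a sale is a sale. A sale also remains one if its prices are lowered to other red costs by a nondecreasing map. The next lemma shows that certificates with short descriptions suffice. Let $J$ be a union of $m$ disjoint bands of ratio $W$, and let $\OPT_J$ be the largest revenue of a sale with prices in $J$.

\begin{lemma}\label{lem:sparse}
Let $0<\eps<1/3$ and $s=\lceil m(1+\log_{1+\eps}W)/\eps\rceil$. There is a certified list with nonincreasing prices in $J$ and revenue at least $(1-3\eps)\OPT_J$ that satisfies (b), (c) and
\begin{enumerate}
\item[(d)] each $S_e$ is a union of at most $s$ of the $p(e)$-clusters;
\item[(e)] each $S_e$ contains at most $sW$ listed edges that are cheaper than $e$ and in the same band.
\end{enumerate}
\end{lemma}
\begin{proof}
Cut $J$ into at most $\eps s$ intervals of ratio $1+\eps$, and let $\Pi$ consist of the least red cost in each. Let $F$ be a best sale with prices in $\Pi$, so that $p(F)\ge\OPT_J/(1+\eps)$. Arrange $F$ as in Lemma~\ref{lem:cert} and fix $c\in\Pi$.

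Suppose that $t$ edges of price $c$ violate (d). By (a) and (b), there are $ts$ blue edges forming a forest on the $c$-clusters. They can all be sold at price $c$, so $tc\le p(F)/s$. If $t$ edges of price $c$ violate (e), each of their disjoint certificates contains edges of $F$ of total price at least $sc$. Again $tc\le p(F)/s$. Deleting all violating edges, and keeping the certificates of the others, therefore loses at most $2\eps p(F)$.
\end{proof}

\section{Inapproximability with Bounded Costs}\label{sec:four}

\begin{theorem}\label{thm:four}
For every $\eps>0$ there are a constant $W$ and a polynomial-time reduction from 3SAT formulas of size $N$ to \SM{} instances with $n\le N^{1+o(1)}$ and cost ratio at most $W$, such that $\OPT\ge1-\eps$ if the formula is satisfiable and $\OPT\le1/4+\eps$ otherwise.
\end{theorem}

Both of our reductions start from \LC. An instance consists of a bipartite graph with sides $X$ and $Y$, alphabets $\Sigma_X$ and $\Sigma_Y$, and a map $\pi_e:\Sigma_X\to\Sigma_Y$ for each edge $e$. A labeling of the vertices satisfies $e=xy$ if $\pi_e$ maps the label of $x$ to that of $y$. We use the following result of Moshkovitz and Raz \cite[Theorem~11]{MR}, in the form stated in \cite[Theorem~2.2]{Rub}.

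\begin{proposition}\label{prop:mr}
For every fixed $\xi>0$ there is a polynomial-time reduction from 3SAT formulas of size $N$ to biregular \LC{} instances with $N^{1+o(1)}$ vertices, whose degrees and alphabet sizes are bounded in terms of $\xi$. If the formula is satisfiable, some labeling satisfies all edges. Otherwise no labeling satisfies more than a fraction $\xi$ of them.
\end{proposition}

\subsection{An intermediate problem}

We first eliminate the prices. An instance of \NC{} has a ground set $U$ and \emph{stages} $1,\dots,T$. Stage $t$ has a partition $\mathcal P_t$ of $U$, a weight $w_t>0$, and a set $E_t$ of \emph{links}. A link joins two elements of $U$; loops and parallel links are allowed. Each partition refines the previous one, $\mathcal P_T$ consists of singletons, and $w_1\ge\dots\ge w_T$.

For a set $A$ of links, let $G_t(A)$ be the graph whose vertices are the parts of $\mathcal P_t$ and whose edges are the links of $A$ from stages $t,\dots,T$. A component of $G_t(A)$ \emph{scores} if it contains a link of $A\cap E_t$. The \emph{value} of $A$ is the sum over $t$ of $w_t$ times the number of scoring components of $G_t(A)$. Let $\val$ be the largest value. The \emph{load} of the instance is
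\[
\Lambda=\sum_t w_t(|E_t|+d_t),
\]
where $d_t$ counts the pairs of distinct parts of $\mathcal P_t$ joined by a link of stage at least $t$.

\begin{lemma}\label{lem:transfer}
Given such an instance and an integer $L\ge2$, one can construct a \SM{} instance with $|U|L^{TL}$ vertices and red costs $c_\ell=w_{\lceil \ell/L\rceil}/L^{\ell+1}$, for $\ell\in[TL]$, such that
\[
(1-1/L)\,\val\le\OPT\le\val+3\Lambda/L.
\]
The construction takes polynomial time when $T$ and $L$ are bounded.
\end{lemma}
\begin{proof}
The vertex set is $U\times[L]^{TL}$. We call $\ell\in[TL]$ a \emph{level} of stage $\lceil\ell/L\rceil$. For a word $\omega$ over $[L]$, the \emph{copy} $\omega$ consists of the vertices whose word starts with $\omega$. For a level $\ell$ of stage $t$, a part $C\in\mathcal P_t$ and a word $\omega$ of length $\ell$, the \emph{cell} $(C,\omega)$ consists of the vertices of copy $\omega$ whose first coordinate is in $C$. The only cell of level $0$ is $V$. Within each cell of level $\ell-1$, join the cells of level $\ell$ by a tree of red edges of cost $c_\ell$. The $c_\ell$-clusters are then the cells of level $\ell$.

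For each link $uv\in E_t$, level $\ell$ of stage $t$, word $\omega$ of length $\ell-1$, and $i\in[L-1]$, add a blue edge between $(u,\omega\,i\,1\cdots1)$ and $(v,\omega\,(i+1)\,1\cdots1)$. This edge lies inside copy $\omega$. We say that it has level $\ell$ and \emph{nominal price} $c_\ell$. The nominal prices of the edges arising from one link of $E_t$ add up to $(1-1/L)w_t$.

\medskip\noindent\emph{Lower bound.}
Given $A$, pick one link of $A\cap E_t$ in each scoring component of each $G_t(A)$. Offer all edges arising from the picked links at their nominal prices. For a level $\ell$ of stage $t$, partition $V$ according to the component of $G_t(A)$ and the copy of length $\ell$. No red or offered edge cheaper than $c_\ell$ leaves a class of this partition, and the offered edges of level $\ell$ form disjoint paths on the classes. Hence all offered edges are bought.

\medskip\noindent\emph{Upper bound.}
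Consider a sale. Since $c_{\ell+1}\le c_\ell/L$, the edges sold below their nominal price earn at most $\sum_tw_t|E_t|/L$.

Suppose that an edge is sold above its nominal price, at $c_\ell$ with $\ell$ in stage $t$. It then joins two cells $(C,\omega)$ and $(C',\omega)$ of level $\ell$, where $\{C,C'\}$ is one of the pairs counted by $d_t$. Fix $t$ and this pair. If two such edges had words $\omega$ and $\omega'$, with $\omega$ a prefix of $\omega'$ or equal to it, both would join the same two $c_{|\omega|}$-clusters. One has price $c_{|\omega|}$ and the other costs no more, so they could not both be bought. The words are thus prefix-free, which gives $\sum L^{-|\omega|}\le1$. So the edges sold above their nominal price earn at most $\sum_tw_td_t/L$.

Let $F$ be the sale formed by the remaining edges, and apply Lemma~\ref{lem:cert} to it. If $f\in F$ has level $\ell$, then by (a) its certificate $S_f$ lies inside a copy $\omega_f$ of length $\ell$. Call $f$ \emph{terminal} if this copy contains no edge of $F$ of greater level arising from the same link. For a fixed link, no word $\omega_f$ of a terminal edge is a proper prefix of another, and each word occurs at most twice. So the terminal edges earn at most $2\sum_tw_t|E_t|/L$.

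It remains to show that the nonterminal edges earn at most $\val$. Choose a uniform word $\omega\in[L]^{TL}$, and write $\omega|\ell$ for its prefix of length $\ell$. Independently choose a uniform level $\ell_t$ in each stage. Put a link of $E_t$ in $A$ if it gives rise to an edge of $F$ of level greater than $\ell_t$ inside copy $\omega|\ell_t$. Every edge of $G_t(A)$ is then represented inside copy $\omega|\ell_t$ by an edge of $F$ cheaper than $c_{\ell_t}$.

A nonterminal edge $f$ of level $\ell$ and stage $t$ satisfies $\ell=\ell_t$ and $\omega_f=\omega|\ell$ with probability $L^{-\ell-1}=p(f)/w_t$. In that case its link belongs to $A$, and so to a scoring component of $G_t(A)$. By (a), $S_f$ contains the cell $(C,\omega_f)$ for every part $C$ in this component. By (b), different such edges $f$ yield different components. The expected value of $A$ is therefore at least the revenue of the nonterminal edges.
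\end{proof}

\subsection{Sites and options}

The factor $4$ comes from a weighted acyclic digraph without large directed cuts (compare~\cite{ABGLS}). Fix $r\ge1$. The \emph{layers} are the binary words of length $r$, numbered $1,\dots,2^r$ in lexicographic order. Draw a pair of layers $j<i$ as follows. Choose a uniform length in $\{0,\dots,r-1\}$ and a uniform word $\omega$ of that length. Then let $j$ and $i$ be independent uniform extensions of $\omega0$ and $\omega1$. Let $\nu_i$ be the marginal probability of $i$; it is positive for all $i>1$.

\begin{lemma}\label{lem:dicut}
Every function $g$ from the layers to $[0,1]$ satisfies $\E[g(i)(1-g(j))]\le1/4+1/\sqrt r$.
\end{lemma}
\begin{proof}
Given $\omega$, write the means of $g(i)$ and $g(j)$ as $\mu+d$ and $\mu-d$. The conditional expectation is $\mu(1-\mu)+d+d^2$. The numbers $\pm d$ are the increments of the martingale obtained by revealing the argument of $g$ one bit at a time. Their mean squares add up to $\operatorname{Var}g\le1/4$ over the $r$ steps. So $\E d^2\le1/(4r)$, and the bound follows.
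\end{proof}

Fix an integer $q\ge2$ and $\eta>0$, and apply Proposition~\ref{prop:mr} with $\xi=\eta^3/q$. A \emph{site} is a triple $\sigma=(i,y,z)$, where $i$ is a layer, $y\in Y$ and $z\in[q]^{\Sigma_Y}$. Let $n_0$ be the number of sites in a layer.

Let $\sigma=(i,y,z)$ with $i>1$. An \emph{option} $o$ of $\sigma$ assigns a label $o(e)\in\Sigma_X$ to each edge $e$ at $y$. A \emph{probe} $\tau$ of $\sigma$ consists of a layer $j$ drawn conditionally on $i$, a uniform edge $e=xy$ at $y$, a uniform edge $e'=xy'$ at $x$, and a uniform $z'\in[q]^{\Sigma_Y}$. The \emph{target} $\phi(\sigma,o,\tau)$ is the site $(j,y',z'')$, where $z''$ is $z'$ with coordinate $\pi_{e'}(o(e))$ reset to $1$. After numbering the edges at each vertex and repeating outcomes, we may view options as elements of $[Q]$ and probes as uniform elements of $[K]$. Here $Q$ and $K$ are bounded and do not depend on $\sigma$.

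\begin{lemma}\label{lem:sites}
If the formula is satisfiable, there is a set $Z$ containing a fraction $1/q$ of the sites of each layer such that every site outside layer $1$ has an option with all its targets in $Z$. Otherwise, every function $g$ from the sites to $[0,1]$ satisfies
\begin{equation}\label{eq:sites}
\sum_{i>1}\nu_i\,\E_{\sigma\text{ in layer }i}\Bigl[g(\sigma)\max_o\E_\tau\bigl[1-g(\phi(\sigma,o,\tau))\bigr]\Bigr]\le\frac14+\frac1{\sqrt r}+2\eta .
\end{equation}
\end{lemma}
\begin{proof}
Given a labeling that satisfies all edges, put $(i,y,z)$ in $Z$ if $z$ equals $1$ at the label of $y$. Use the option that assigns to each edge $xy$ the label of $x$.

Now let the formula be unsatisfiable. Write $\bar g(j,y)=\E_zg(j,y,z)$, and for $c\in\Sigma_Y$ let
\[
d(j,y,c)=\bar g(j,y)-\E_z[g(j,y,z)\mid z_c=1].
\]
The functions $(q\mathbf 1[z_c=1]-1)/\sqrt{q-1}$ are orthonormal, so $\sum_cd(j,y,c)^2\le q$ by Bessel's inequality. Hence at most $q/\eta^2$ labels $c$ have $d(j,y,c)>\eta$. Call them \emph{exceptional} for $(j,y)$. Put
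\[
\zeta(j,x)=\max_{b\in\Sigma_X}\E_{e'=xy'}\max\{0,d(j,y',\pi_{e'}(b))\}.
\]
Fix $j$. Label each $x$ by a maximizing $b$, and each $y'$ by a random exceptional label if it has one. Soundness shows that the label of $x$ projects to an exceptional label on at most a fraction $\xi q/\eta^2=\eta$ of the edges. Thus $\E_x\zeta(j,x)\le2\eta$.

Let $g_x(i)$ be the average of $\bar g(i,y)$ over the edges $xy$ at $x$. By biregularity, the left side of~\eqref{eq:sites} is at most
\[
\E_x\E_{(i,j)}\bigl[g_x(i)\bigl(1-g_x(j)+\zeta(j,x)\bigr)\bigr].
\]
Apply Lemma~\ref{lem:dicut} to each $g_x$.
\end{proof}

We now build an instance in which a site earns value through one option only, and only by giving up its use as a target.

\begin{proof}[Proof of Theorem~\ref{thm:four}]
Let $M$ be a large integer. Each site of layer $i$ has $M^i$ \emph{slots}, indexed by the residues modulo $M^i$. The stages are the tuples $(i,o,\tau,h)$ with $i>1$, $o\in[Q]$, $\tau\in[K]$ and $h\in[M^{i-1}]$, in lexicographic order. Such a stage has weight $\nu_i/(n_0KM^{2i-1})$. The weights are nonincreasing when $M$ is large.

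In stage $(i,o,\tau,h)$, every slot of every site $\sigma$ of layer $i$ has one link, whose other end is a new element called a \emph{head}. The \emph{host} of this head is slot $h\bmod M^j$ of the target $\phi(\sigma,o,\tau)$, where $j<i$ is the layer of that target. The ground set consists of all slots and heads. The partition of stage $(i,o,\tau,h)$ has the following parts:
\begin{itemize}
\item each head of a stage $(i',o',\cdot,\cdot)$ with $(i',o')\le(i,o)$, as a singleton;
\item each slot of layer at most $i$, together with the remaining heads that it hosts;
\item all other elements, if there are any, as one part called the \emph{hub}.
\end{itemize}
Each partition refines the previous one, and the last consists of singletons.

\medskip\noindent\emph{Satisfiable case.}
For each site outside $Z$ and layer $1$, choose the option given by Lemma~\ref{lem:sites}, and take all links of its slots that belong to this option. The heads of these links are hosted in $Z$. So in each of the $KM^{i-1}$ stages of its option, a slot of such a site of layer $i$ is the center of a star that forms a scoring component. The value is $\sum_i\nu_i(1-1/q)=1-1/q$.

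\medskip\noindent\emph{Unsatisfiable case.}
Fix a set $A$ of links. In a stage of layer $i$, call a component \emph{clean} if it contains neither the hub nor a slot of an earlier layer. At most $2n_0M^{i-1}$ components are not clean. Layer $i$ has $QKM^{i-1}$ stages, so over all layers these components contribute at most $2Q/M$.

Say that a slot \emph{scores} in a stage if its link of that stage belongs to $A$ and lies in a clean component. Every clean scoring component contains such a slot. If a slot scores in a stage of option $o$, then:
\begin{enumerate}
\item[(i)] $A$ contains none of its links from later options. The head of such a link would still be in the part of a slot of an earlier layer.
\item[(ii)] $A$ contains no link whose head it hosts. That head would be in the part of the slot, and the other end of the link would be in the hub.
\end{enumerate}
Call a slot \emph{active} if it ever scores, and let $g(\sigma)$ be the fraction of active slots of $\sigma$. By (i), each slot scores for at most one option. By (ii), it scores in a stage only if the host of the corresponding head is inactive. As $h$ varies, this host is uniform among the slots of the target. So an active slot of a site $\sigma$ of layer $i$ scores at most
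\[
KM^{i-1}\max_o\E_\tau[1-g(\phi(\sigma,o,\tau))]
\]
times. By~\eqref{eq:sites}, $\val\le1/4+1/\sqrt r+2\eta+2Q/M$.

Choose $r$, $q$ and $\eta$ in terms of $\eps$, and then choose $M$. There are $O(1)$ stages and $O(n_0)$ elements and links, and all weights are $\Theta(1/n_0)$. Hence $\Lambda=O(1)$. Lemma~\ref{lem:transfer} with a large constant $L$ gives the required instance, with $O(n_0)\le N^{1+o(1)}$ vertices and bounded cost ratio.
\end{proof}

\section{Inapproximability with Several Bands}\label{sec:bands}

\begin{theorem}\label{thm:bands}
For all $m\ge1$ and $\eps>0$ there are a constant $W$ and a polynomial-time reduction from 3SAT formulas of size $N$ to \SM{} instances with $n\le N^{m+o(1)}$ whose red costs lie in $m$ bands of ratio $W$, such that $\OPT\ge m+1-\eps$ if the formula is satisfiable and $\OPT\le1+\eps$ otherwise.
\end{theorem}

To earn revenue in a band, the leader will have to split a set system into small groups. If the formula is unsatisfiable, each such split loses half of the pairs that lie in a common set. The lost pairs cannot be recovered in later bands. The set system comes from the construction of~\cite{Feige}.

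\begin{lemma}\label{lem:blocks}
For every $\eta>0$ one can compute from the formula, in polynomial time, a set $U$ of $N^{1+o(1)}$ points and a family of subsets called \emph{blocks}. All blocks have the same size $a$, each point is in at most $\Delta$ blocks, and $a$ and $\Delta$ are bounded in terms of $\eta$. If the formula is satisfiable, some of the blocks partition $U$. Otherwise, any disjoint sets $C_1,C_2,\dots$, each contained in a block, satisfy
\[
\sum_i|C_i|^2\le(1/2+\eta)\,a|U|.
\]
\end{lemma}
\begin{proof}
We choose constants $t_0,D,h,\xi$ in this order, with $e^{-t_0}\le\eta/2$, and apply Proposition~\ref{prop:mr}. A point is a tuple $(y,e_1,\dots,e_D,z)$, where each $e_i=x_iy$ is an edge at $y\in Y$ and $z\in[D]^{\Sigma_Y}$. For $x\in X$ and $b\in\Sigma_X$, block $(x,b)$ contains this point if some $i$ satisfies $x_i=x$ and $z_{\pi_{e_i}(b)}=i$. Each point is in at most $D|\Sigma_X|$ blocks. Each block has size at most $a=|U|/|X|$, and we discard those that are smaller. The $|X|$ blocks given by a satisfying labeling cover $U$, so they have size $a$ and are disjoint.

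Let the formula be unsatisfiable. We claim that any $t|X|$ blocks cover at most a fraction $1-e^{-t}+\eta/2$ of $U$. This is trivial for $t>t_0$. For $t\le t_0$, the blocks define lists $L_x\subseteq\Sigma_X$ of average size $t$. For a random point, some $L_{x_i}$ has more than $h$ labels with probability at most $Dt_0/h$. For $i\ne i'$, the probability that $L_{x_i}$ and $L_{x_{i'}}$ both have at most $h$ labels and have intersecting projections is at most $h^2\xi$. To see this, label each $x$ at random from its list, label each $y$ by projecting a random list element along a random edge, and apply soundness.

When the $D$ projected lists are disjoint, a random $z$ gives an uncovered point with probability at least $(1-1/D)^{\sum_i|L_{x_i}|}$. By Jensen's inequality, the uncovered fraction of $U$ is at least
\[
(1-1/D)^{Dt}-Dt_0/h-D^2h^2\xi\ge e^{-t}-\eta/2
\]
for suitable constants. This proves the claim.

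Order the $C_i$ by nonincreasing size. For $t>0$ let $f(t)=|C_{\lceil t|X|\rceil}|/a$, with $f=0$ past the last set. For $0<u<1$, the set $\{f>u\}$ is an interval $(0,t_u]$ with $t_u|X|$ an integer. By the claim,
\[
\int f^2=\int_0^1\!\!\int_0^{t_u}f(t)\,dt\,du\le\int_0^1(1-e^{-t_u})\,du+\frac\eta2=\int f(t)e^{-t}\,dt+\frac\eta2\le\frac12\int f^2+\frac14+\frac\eta2 .
\]
Hence $\sum_i|C_i|^2/(a|U|)=\int f^2\le1/2+\eta$.
\end{proof}

Fix $\eta\le1/2$ and a large integer $M$. We first make the blocks nearly disjoint. Color them with $\chi=a\Delta$ colors so that intersecting blocks get different colors. For $j\in[m]$ and an integer $K_j$, let $U_j=U\times[K_j]^\chi$. Its blocks are the sets
\[
H\times\{z:z_{\mathrm{color}(H)}=\kappa\},\qquad H\text{ a block of }U,\quad\kappa\in[K_j].
\]
They have a common size $a_j$, and any two share at most $a_j/K_j$ points. Each point is in at most $\Delta$ of them. In the satisfiable case some of them partition $U_j$.

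For $0\le i<j\le m$, let $U_{ij}=U_{i+1}\times\dots\times U_j$. Its blocks are the products of blocks, and have size $a_{ij}=a_{i+1}\cdots a_j$. With $a_{00}=1$, we choose successively
\[
K_{i+1}=\lceil4\Delta^{3m}Ma_{0i}/\eta^3\rceil .
\]
The \emph{cylinder} of a set $C\subseteq U_{ij}$ is its preimage in $U_{im}$. Its \emph{mass} is
\[
\mu(C)=\frac1{a_{ij}|U_{ij}|}\sum_{H\text{ block of }U_{ij}}|C\cap H|^2.
\]

\begin{lemma}\label{lem:half}
Let the formula be unsatisfiable, and fix $i<m$. Consider a family of sets $C\subseteq U_{ij}$, where $j>i$ may depend on $C$, with $|C|\le Ma_{0j}$ and with pairwise disjoint cylinders. Their total mass is at most $\beta:=1/2+3\eta$.
\end{lemma}
\begin{proof}
Put $\theta=\eta/\Delta^m$. Call a block $H$ of $U_{ij}$ \emph{heavy} for $C$ if $|C\cap H|\ge\theta a_{ij}$. We have $\sum_H|C\cap H|\le\Delta^m|C|$. So the other blocks contribute at most $\eta|C|/|U_{ij}|$ to $\mu(C)$, and at most $\eta$ over the whole family. For the same reason, at most $\Delta^mMa_{0i}/\theta$ blocks are heavy for $C$.

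For a heavy block $H$, let $C_H$ consist of the points of $C\cap H$ that lie in no other block heavy for $C$. Two blocks share at most $a_{ij}/K_{i+1}$ points, so the choice of $K_{i+1}$ gives $|C_H|\ge(1-\eta/4)|C\cap H|$.

Write $U_{im}=U\times\Omega$ by splitting off the factor $U$ of $U_{i+1}$. The cylinder of $H$ has the form $H_0\times\Omega_H$, where $H_0$ is a block of $U$ and $|\Omega_H|/|\Omega|=a_{ij}|U|/(a|U_{ij}|)$. For $\omega\in\Omega$, let $C_H^\omega\subseteq H_0$ be the slice at $\omega$ of the cylinder of $C_H$. It is empty unless $\omega\in\Omega_H$, and its mean size is $|C_H||U|/|U_{ij}|$. By Cauchy--Schwarz,
\[
\frac{|C_H|^2}{a_{ij}|U_{ij}|}\le\frac{\E_\omega|C_H^\omega|^2}{a|U|}.
\]
For fixed $\omega$, the slices of all the pairs $(C,H)$ are disjoint. By Lemma~\ref{lem:blocks}, the right sides add up to at most $1/2+\eta$. So the total mass is at most $\eta+(1/2+\eta)/(1-\eta/4)^2\le\beta$.
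\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bands}]
We define an instance of \NC{} on $U_{0m}$ whose stages form $m$ consecutive \emph{phases}. Throughout phase $j$ the partition is given by the first $j$ coordinates, and we identify its parts with the points of $U_{0j}$. Number the points of each block of $U_{0j}$. Phase $j$ has one stage for each $(h,h')\in[a_{0j}]^2$. In that stage every block has one link, joining arbitrary representatives of its $h$th and $h'$th points. The weight is $v_j/(a_{0j}|U_{0j}|)$, where $v_m=2$ and $v_j=1$ for $j<m$. These weights are nonincreasing.

The number of stages is bounded. Every link of phase at least $j$ projects into a block of $U_{0j}$, so $|E_t|$ and $d_t$ are at most $\Delta^ma_{0j}|U_{0j}|$ in phase $j$. Thus $\Lambda=O(1)$.

\medskip\noindent\emph{Satisfiable case.}
Partition each $U_j$ into blocks, and take the links of all products of these blocks. In each stage of phase $j$, each of the $|U_{0j}|/a_{0j}$ chosen products contains a scoring component. The value is $\sum_jv_j=m+1$.

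\medskip\noindent\emph{Unsatisfiable case.}
Fix a set of links. Call a component in a stage of phase $j$ \emph{small} if it has at most $Ma_{0j}$ points. The other components contribute at most $v_j/M$ in this phase. Components only split as the stages advance. So the maximal sets among the small components of phase $j$ are disjoint; call them the \emph{groups} of phase $j$. A small scoring component contains a link of its stage, and that link lies inside a group. Hence the small components of phase $j$ contribute at most $\sum_Cv_j\mu(C)$, summed over its groups. We call $v_j\mu(C)$ the \emph{share} of $C$.

The cylinder of a group is either contained in, or disjoint from, that of a group of an earlier phase. The \emph{parent} of a group is the group of the latest earlier phase whose cylinder contains its own, if there is one. Children of one parent have disjoint cylinders, and so do the groups without a parent. By Lemma~\ref{lem:half}, the latter have total mass at most $\beta$.

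Let $C$ be a group of phase $i$, and let $C'$ be a child in phase $j$. For $u\in C$, let $C'_u\subseteq U_{ij}$ be the fiber of $C'$ over $u$. For blocks $H$ of $U_{0i}$ and $H'$ of $U_{ij}$, Cauchy--Schwarz gives
\[
|C'\cap(H\times H')|^2\le|C\cap H|\sum_{u\in C\cap H}|C'_u\cap H'|^2 .
\]
Therefore
\[
\mu(C')\le\frac1{a_{0i}|U_{0i}|}\sum_H|C\cap H|\sum_{u\in C\cap H}\mu(C'_u).
\]
For each $u$, Lemma~\ref{lem:half} applies to the fibers over $u$ of all the children. So the children of $C$ have total mass at most $\beta\mu(C)$.

By downward induction on $i$, the shares of a group $C$ of phase $i$ and of its descendants add up to at most $2(2\beta)^{m-i}\mu(C)$. This is clear for $i=m$. For $i<m$ the sum is at most $\mu(C)+2(2\beta)^{m-i-1}\beta\mu(C)$, which suffices because $2\beta\ge1$. Summing over the groups without a parent gives
\[
\val\le(1+6\eta)^m+(m+1)/M.
\]
Take $\eta$ small and $M$ large, and apply Lemma~\ref{lem:transfer} with a large constant $L$. The costs arising from one phase lie in a band of bounded ratio, and $n=O(|U|^m)\le N^{m+o(1)}$.
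\end{proof}

\section{Linear Programming Relaxation}\label{sec:lp}

Let $J$, $\eps$ and $s$ be as in Lemma~\ref{lem:sparse}. Number the bands $1,\dots,m$, starting with the most expensive.

A \emph{piece} $P$ of band $j$ is a nonempty certified list of at most $sW+1$ edges with nonincreasing prices in band $j$, whose certificates satisfy (d) and are all contained in the first one. The first edge is the \emph{root} of $P$, and its certificate is the \emph{domain} of $P$. Every other edge of $P$ has both ends in the domain.

A \emph{chain} is a sequence of pieces with strictly increasing band numbers, such that each domain contains the next and no edge leaves a certificate of an earlier piece. In particular, each edge has both ends in the domains of all earlier pieces. For a nonempty chain $\gamma$, we write $b(\gamma)$, $S(\gamma)$, $c(\gamma)$ and $p(\gamma)$ for the band, domain, root price and total price of its \emph{last} piece. The empty chain has $b(\emptyset)=0$. We write $\gamma\prec\gamma'$ if $\gamma$ is a proper prefix of $\gamma'$. There are $n^{O(ms^2W)}$ chains, and they can be enumerated in that time.

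Define
\[
\lambda_m=\tfrac12,\qquad\lambda_{j-1}=\lambda_j(1-\lambda_j)\quad(j=m,\dots,1),\qquad\psi(i,j)=\prod_{i<l\le j}(1-\lambda_l).
\]
The reciprocals of $\lambda_{m-1},\dots,\lambda_0$ are $\rho_1,\dots,\rho_m$. Hence
\begin{equation}\label{eq:lambda}
\lambda_j\,\psi(0,j)=\lambda_0=1/\rho_m\qquad\text{for all }j\in[m].
\end{equation}
If $\gamma'$ is obtained from $\gamma$ by appending pieces of bands $j_1<\dots<j_t$, let
\[
\alpha(\gamma,\gamma')=(1-\lambda_{j_1})\cdots(1-\lambda_{j_{t-1}})\,\lambda_{j_t}.
\]
To interpret this number, imagine that each piece of band $j$ is selected independently with probability $\lambda_j$. Then $\alpha(\gamma,\gamma')$ is the probability that the last piece of $\gamma'$ is the first one selected after $\gamma$.

The program has one variable for each chain:
\begin{align}
(\LP)\qquad\max\ &\sum_{\gamma\ne\emptyset}p(\gamma)\,x_\gamma\nonumber\\
\text{s.t. }&\sum_{\substack{\gamma'\succ\gamma\\ b(\gamma')\le j,\ v\in S(\gamma')}}\alpha(\gamma,\gamma')\,x_{\gamma'}\le\bigl(1-\psi(b(\gamma),j)\bigr)\,x_\gamma
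&&\forall\gamma,\ \forall j>b(\gamma),\ \forall v\in V;\label{eq:pack}\\
&x_\emptyset=1,\qquad x\ge0.\nonumber
\end{align}
For $m=1$ it simply asks for a fractional packing of the domains. In general, \eqref{eq:pack} bounds all variables, and it forces $x_{\gamma'}=0$ whenever $\gamma\prec\gamma'$ and $x_\gamma=0$.

\begin{proposition}\label{prop:lp}
We have $(\LP)\ge(1-3\eps)\OPT_J$.
\end{proposition}
\begin{proof}
Take the list of Lemma~\ref{lem:sparse}. Call an edge a root if its certificate meets no certificate of a more expensive edge in the same band. By (b), the roots of one band have disjoint certificates. By (c), every other edge of that band lies, together with its certificate, inside the certificate of a unique root of the band, which is more expensive. By (d) and (e), each root and the edges assigned to it form a piece.

By (c), a domain of an earlier band either contains a given domain or is disjoint from it. Associate with each piece $P$ the sequence of pieces of earlier bands whose domains contain its domain, followed by $P$ itself. This is a chain. Set $x_\gamma=1$ for these chains and for $\emptyset$, and $x_\gamma=0$ otherwise. The objective value is the revenue of the list.

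The support of $x$ is closed under taking prefixes, so~\eqref{eq:pack} holds when $x_\gamma=0$. When $x_\gamma=1$, the chains that contribute to its left side are obtained from $\gamma$ by appending one piece at a time, say of bands $j_1<\dots<j_t\le j$. The sum telescopes to $1-\prod_l(1-\lambda_{j_l})\le1-\psi(b(\gamma),j)$.
\end{proof}

\section{The Rounding Algorithm}\label{sec:alg}

Fix an optimal solution $x$ of the program. We define a procedure $\textsc{Round}(\gamma,D)$, where $x_\gamma>0$ and $D\subseteq V$, and we run $\textsc{Round}(\emptyset,V)$.

Let $\gamma_1,\gamma_2,\dots$ be all the chains in the support of $x$ that have $\gamma$ as a proper prefix, ordered so that $c(\gamma_1)\ge c(\gamma_2)\ge\cdots$. Put
\[
y_i=\alpha(\gamma,\gamma_i)\frac{x_{\gamma_i}}{x_\gamma},\qquad f_i(v)=1-\sum_{l<i:\ v\in S(\gamma_l)}y_l .
\]
Since $b(\gamma_l)\le b(\gamma_i)$ for $l\le i$, constraint~\eqref{eq:pack} gives
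\begin{equation}\label{eq:free}
f_i(v)\ge f_{i+1}(v)\ge\psi(b(\gamma),b(\gamma_i))>0\qquad\text{for all }v\in V.
\end{equation}
In particular $y_i\le f_i(v)$ for $v\in S(\gamma_i)$. At the start of the call, all vertices of $D$ are \emph{free}. Step $i$ is as follows, where $P$ is the last piece of $\gamma_i$.
\begin{enumerate}
\item Draw a fresh uniform $\theta_i\in[0,1]$. Let $D_i$ be the set of free vertices $v\in D\cap S(\gamma_i)$ with $\theta_i\le y_i/f_i(v)$. These vertices are no longer free in this call.
\item Output the root of $P$ if one of its ends is in $D_i$ and the other is a free vertex of $D$.
\item Output, in order, the other edges of $P$ that have both ends in $D_i$.
\item Call $\textsc{Round}(\gamma_i,D_i)$.
\end{enumerate}
An edge that is output keeps its price from $P$. Its certificate $S$ is replaced by $S\cap D_i$.

\begin{lemma}\label{lem:valid}
The output is a certified list, and hence a sale.
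\end{lemma}
\begin{proof}
By induction on the depth of the call, $D_i$ is a union of $c(\gamma_i)$-clusters. Indeed, so are $D$ and all the sets $S(\gamma_l)$ with $l\le i$, and therefore two vertices of one such cluster are treated alike up to step $i$. Thus $S\cap D_i$ is a certificate.

Note that every edge output during $\textsc{Round}(\gamma,D)$, including its subcalls, has both ends in $D$. Suppose that an output edge $e'$ leaves the certificate of another output edge $e$. Consider the deepest call during which both are output. Say that $e$ is output in its step $i$ and $e'$ in its step $i'$, directly or in a subcall. The certificate of $e$ lies in $D_i$, so $e'$ has an end in $D_i$.

If $i'\ne i$, then $e'$ does not have both ends in $D_{i'}$. So it is the root output in step $i'$, and its end in $D_i$ was free at that time. Hence $i'<i$ and $p(e')=c(\gamma_{i'})\ge c(\gamma_i)\ge p(e)$, as required.

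If $i'=i$, the earlier of the two edges is output directly. If this is $e'$, then $p(e')\ge p(e)$, as required. If it is $e$, then $e'$ comes later in the same piece, or belongs to a later piece of a chain extending $\gamma_i$. Then $e'$ does not leave the original certificate $S$ of $e$, and it has both ends in $D_i$. So it does not leave $S\cap D_i$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:revenue}
The expected revenue is at least $(\LP)/\rho_m$.
\end{lemma}
\begin{proof}
Consider a call $\textsc{Round}(\gamma,D)$ and vertices $u,v\in D$. By induction on $i$, the vertex $v$ is free before step $i$ with probability $f_i(v)$. This event says that each of the independent variables $\theta_l$ with $l<i$ exceeds a fixed threshold depending on $v$. The same holds for $u$. Since $1-\max\{t,t'\}\ge(1-t)(1-t')$ for $t,t'\in[0,1]$, both vertices are free with probability at least $f_i(u)f_i(v)$.

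If $u,v\in S(\gamma_i)$, they therefore both join $D_i$ with probability at least
\[
f_i(u)f_i(v)\,\frac{y_i}{\max\{f_i(u),f_i(v)\}}=y_i\min\{f_i(u),f_i(v)\}.
\]
If only $u$ is in $S(\gamma_i)$, then $u$ joins $D_i$ while $v$ is free with probability at least $y_if_i(v)$. By~\eqref{eq:free}, both bounds are at least $y_i\,\psi(b(\gamma),b(\gamma_i))$.

Now let $\gamma$ be a nonempty chain with $x_\gamma>0$, and let $e$ be an edge of its last piece. A \emph{route} to $\gamma$ is a sequence $\emptyset=\gamma^0\prec\dots\prec\gamma^t=\gamma$; it specifies a sequence of nested calls. Both ends of $e$ lie in $S(\gamma^l)$ for $0<l<t$. Each call uses fresh randomness, so $e$ is output at the end of this route with probability at least
\[
\prod_{l=1}^t\alpha(\gamma^{l-1},\gamma^l)\,\frac{x_{\gamma^l}}{x_{\gamma^{l-1}}}\,\psi\bigl(b(\gamma^{l-1}),b(\gamma^l)\bigr)
=x_\gamma\,\psi(0,b(\gamma))\prod_{l=1}^t\alpha(\gamma^{l-1},\gamma^l).
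\]
In the last product, a piece of band $j$ contributes $\lambda_j$ if the route stops at it and $1-\lambda_j$ otherwise. A route stops at the last piece and at an arbitrary subset of the others. So these products add up to $\lambda_{b(\gamma)}$. By~\eqref{eq:lambda}, the probabilities of all routes add up to at least $x_\gamma/\rho_m$. Multiply by $p(e)$ and sum over $e$ and $\gamma$. No edge is counted twice in the revenue, by Lemmas~\ref{lem:cert} and~\ref{lem:valid}.
\end{proof}

\begin{theorem}\label{thm:alg}
A sale with prices in $J$ and revenue at least $(1-3\eps)\OPT_J/\rho_m$ can be found deterministically in time $n^{O(m^3\eps^{-4}W\log^2(2W))}$. In particular, for fixed $m$, $W$ and $\eps$, there is a polynomial-time $(\rho_m+\eps)$-approximation when the red costs lie in $m$ bands of ratio $W$. For $m=1$ the ratio is $4+\eps$.
\end{theorem}
\begin{proof}
Solve the program and round it. By Proposition~\ref{prop:lp} and Lemmas~\ref{lem:valid} and~\ref{lem:revenue}, it only remains to remove the randomness. There is one random variable for each route, and there are at most $2^m$ routes to each chain. Each variable is compared with at most $n$ thresholds, which do not depend on the random choices. The event that a given edge is output at the end of a given route is a conjunction of such comparisons. So conditional expectations of the revenue can be computed in time polynomial in the number of routes, and we can fix the variables one by one. The time bound follows from $s=O(m\eps^{-2}\log(2W))$.
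\end{proof}

For arbitrary costs we treat one further band by enumeration.

\begin{theorem}\label{thm:subexp}
For all fixed $m\ge1$ and $\eps>0$, \SM{} has a deterministic $(\rho_m+\eps)$-approximation running in time $2^{\tilde O(n^{1/(m+1)})}$.
\end{theorem}
\begin{proof}
Let $q$ be the best revenue obtainable with a single price. No edge can be sold for more than $q$, and $q\le\OPT\le(1+2\ln n)q$ by \cite[Theorem~3]{C11}. Let $W=\lceil(n/\eps)^{1/(m+1)}\rceil$. The edges of price at most $q/W^{m+1}$ earn at most $\eps q$ in any sale. All other prices lie in the $m+1$ bands $(q/W^{j+1},q/W^j]$, for $0\le j\le m$.

Lemma~\ref{lem:sparse}, applied to these bands, gives a certified list of revenue at least $(1-4\eps)\OPT$ with $s=O(\log n)$. At most $(1+2\ln n)W$ of its edges lie in the top band. Enumerate all certified lists of at most this length that have prices in the top band and satisfy (d). There are $2^{\tilde O(W)}$ of them.

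For each such list, delete all blue edges that leave one of its certificates, and apply Theorem~\ref{thm:alg} with the other $m$ bands. Appending the output to the enumerated list gives a certified list, since the appended edges are cheaper and leave none of the enumerated certificates. For the correct list, none of the cheaper edges of the near-optimal solution is deleted. So the best sale found has revenue at least $(1-7\eps)\OPT/\rho_m$. Rescaling $\eps$ completes the proof.
\end{proof}

\begin{corollary}
Assume SH. For $0<\delta<1$, let $\rho^*(\delta)$ be the infimum of the approximation ratios attainable for \SM{} in deterministic time $2^{O(n^\delta)}$. Then
\[
\max\{4,\lceil1/\delta\rceil\}\le\rho^*(\delta)\le\rho_{\lfloor1/\delta\rfloor}\le1/\delta+\ln(1/\delta)+3 .
\]
In particular, $\rho^*(\delta)=4$ for $1/2<\delta<1$.
\end{corollary}
\begin{proof}
The upper bound is Theorem~\ref{thm:subexp} with $m=\lfloor1/\delta\rfloor$. By Theorem~\ref{thm:four}, a ratio below $4$ would decide 3SAT in time $2^{N^{\delta+o(1)}}$. By Theorem~\ref{thm:bands} with $m=\lceil1/\delta\rceil-1$, a ratio below $\lceil1/\delta\rceil$ would decide it in time $2^{N^{m\delta+o(1)}}$, where $m\delta<1$. Both contradict SH.
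\end{proof}

We close with two questions. For $m\ge2$ bands, our results place the threshold between $\max\{4,m+1\}$ and $\rho_m$, and we do not know its exact value. We also do not know whether the exponent $1/2$ in Theorem~\ref{thm:subexp} is the best possible for ratios just above $4$.

\end{document}
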